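\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\nl}{\mathfrak n}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\osc}{\operatorname{osc}}

\title[Smooth Lyapunov exponents without domination]{Smoothness of Lyapunov exponents without domination for Anosov diffeomorphisms of the three-torus}
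\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37D25, 37D20. Secondary: 37C30.}
\keywords{Lyapunov exponents, Anosov diffeomorphisms, linear response, transversality}

\begin{document}

\begin{abstract}
We study the individual Lyapunov exponents of Anosov diffeomorphisms of the three-torus near a linear automorphism with two non-real eigenvalues. In this region the two-dimensional invariant bundle has no dominated splitting, and the two exponents inside it were known to be continuous. We prove that for every $k$, on an open and dense subset of a neighborhood of the automorphism, the three exponents of the SRB measure are distinct and of class $C^k$ along every smooth family.

The same holds for the measure of maximal entropy, and inside the class of volume preserving diffeomorphisms. Thus the Lyapunov spectrum can be simple and differentiable on an open set of diffeomorphisms whose Oseledets splitting is not dominated.
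\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Lyapunov exponents measure the rates at which nearby trajectories separate. They entered ergodic theory with the theorems of Furstenberg-Kesten \cite{FK} and Oseledets \cite{O}, and they are now among the basic invariants of a smooth dynamical system; see the book \cite{V} for an account. Since they are defined by a limit, their dependence on the system is delicate. The question which concerns us is: \textit{when is a Lyapunov exponent a differentiable function of the system?}

For linear cocycles over a fixed base, the classical sufficient condition is domination, under which Ruelle proved analyticity \cite{R79}. Without domination the typical regularity is much lower. For irreducible and contracting random products of matrices the top exponent is H\"older continuous \cite{LP}, and in general the H\"older exponent may be small \cite{ST,BD}. Smoothness has been recovered from additional structure: a noise with a density \cite{ST}, algebraic matrix entries \cite{Bou}, or monotonicity over a translation \cite{AK}. Avila, Eskin and Viana \cite{AEV} asked whether there is an open set of pairs of matrices, outside the uniformly hyperbolic locus, on which the exponent is $C^k$.

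For diffeomorphisms the question is harder, because the cocycle, the base and the measure all move together. For Anosov systems the entropy, the SRB measure and the \emph{sum} of the positive exponents vary smoothly \cite{KKPW,C,R97}. Near a toral automorphism whose eigenvalues have distinct moduli the Oseledets splitting is dominated, and each exponent is analytic along analytic families \cite{MBC}. In the opposite direction, Bochi and Viana \cite{BV} proved that a volume preserving diffeomorphism can be a $C^1$ continuity point of the exponents only if its Oseledets splitting is trivial or dominated.

In finer topologies there are positive results without domination, but they stop short of differentiability. Backes, Brown and Butler \cite{BBB} proved the continuity of the exponents of Anosov diffeomorphisms with a two-dimensional fiber bunched unstable bundle. Continuity of the exponents in a two-dimensional center bundle was obtained, under various hypotheses, in \cite{LMY,COSY}. For typical fiber bunched cocycles over a fixed hyperbolic base, Duarte, Klein and Poletti \cite{DKP} obtained H\"older continuity. To our knowledge, no open set of diffeomorphisms was known on which two distinct exponents, not separated by a dominated splitting, are differentiable. We show that this happens generically in the first situation where the question arises for Anosov diffeomorphisms.

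\subsection{The setting}

A hyperbolic automorphism of $\T^3$ has either three real eigenvalues of distinct moduli, or a pair of non-real eigenvalues. The first case is dominated, and we consider the second one.

\medskip
{\bf Hypothesis (H)}: {\it
\begin{enumerate}
\item $L$ is a hyperbolic automorphism of $\T^3$ with two non-real eigenvalues.
\item For $f$ close to $L$, $\mu_f$ denotes one of the following measures, the choice being the same for all $f$: the SRB measure of $f$, the SRB measure of $f^{-1}$, or the measure of maximal entropy.
\end{enumerate}}
\medskip

If $f$ preserves the volume, then both SRB measures are equal to the volume. We denote by $\chi_1(f)\geq\chi_2(f)\geq\chi_3(f)$ the Lyapunov exponents of $\mu_f$. When they are distinct, the Oseledets splitting $E_1\oplus E_2\oplus E_3$ is called \emph{dominated} if there is $n$ such that $\|Df^n|_{E_{i+1}}\|\leq\frac12\|Df^n|_{E_i}\|$ almost everywhere, for $i=1,2$.

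\subsection{A simple example}

Let $A_t=\operatorname{diag}(e^t,e^{-t})$ and let $R_\theta$ be the rotation of angle $\theta\in(0,\pi/2)$. The logarithm of the spectral radius of $R_\theta A_t$ vanishes while $\cos\theta\cosh t\leq1$, and then it grows like a square root. So it is not even Lipschitz in $t$. Now multiply matrices $R_{\theta_n}A_t$ with the angles $\theta_n$ independent and uniform on the circle. The exponent becomes
$$
\frac1{\pi}\int_0^\pi\log|A_t(\cos\theta,\sin\theta)|\,d\theta=\log\cosh t,
$$
which is analytic. The reason is that the average over the angle removes the oscillations of functions on the projective line.

A diffeomorphism comes with no noise. However the past of an orbit is random once its future is fixed, and different pasts turn the projective line at different speeds when the point moves along its unstable leaf. We will see that this removes enough of the high frequencies, provided the derivative is nearly conformal.

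\subsection{Regularity of the individual exponents}

Our main result is the following.

\begin{maintheorem}\label{teo:main}
Assume that {\rm(H)} is satisfied and let $k\geq1$. There are a neighborhood $\cU$ of $L$ in $\operatorname{Diff}^\infty(\T^3)$ and an open set $\cO\subset\cU$ with the following properties.
\begin{enumerate}
\item Every $f\in\cU$ is a $C^\infty$ limit of elements of $\cO$. They can be chosen volume preserving if $f$ is volume preserving.
\item For every $f\in\cO$ we have $\chi_1(f)>\chi_2(f)>\chi_3(f)$, and the Oseledets splitting is not dominated.
\item For every $C^\infty$ family $f_\tau$ in $\cO$, with $\tau$ in an open subset of $\R^d$, the three functions $\tau\mapsto\chi_i(f_\tau)$ are of class $C^k$.
\end{enumerate}
\end{maintheorem}

We also obtain a convergent series for the first derivative (Proposition~\ref{p:formula}). The measure $\mu_f$ has dense typical orbits, so part (2) and the theorem of Bochi and Viana quoted above give the following contrast between two topologies.

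\begin{maincor}\label{cor:main}
For every $k$ there is a nonempty $C^\infty$ open set of volume preserving Anosov diffeomorphisms of $\T^3$ on which the Lyapunov spectrum of the volume is $C^k$ along smooth families, while each of its elements is a discontinuity point of the spectrum in the $C^1$ topology.
\end{maincor}

Let us point out the limits of the result. The neighborhood $\cU$ depends on $k$, and we say nothing about the nowhere dense set $\cU\setminus\cO$. The proof uses the motion along unstable leaves, so it does not apply to the pairs of matrices in the question of \cite{AEV}.

\subsection{The method}

We express $\chi_2$ through a Markov operator acting on functions of a one-sided subshift and of the projective line, as in \cite{LP,DKP}. Each derivative with respect to the parameter costs one derivative in the projective variable. The main point is therefore to bound the iterates of this operator in Sobolev norms of high order, although the projective maps expand in some directions.

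The bound comes from a cancellation of the type introduced by Dolgopyat \cite{D98}, under a transversality condition of the type introduced by Tsujii \cite{T01,T08}; see also \cite{AGT}. The selection of good parameters follows Tsujii's idea as well. The closest earlier use of these ideas is due to Zhang \cite{Z}, who proved smooth response for endomorphisms of $\T^2$ close to circle extensions of expanding maps, using the perturbation theory of \cite{GL}. Earlier, Dolgopyat \cite{D04} had obtained differentiability at certain systems with isometric center.

In our case the unperturbed projective extension is a constant rotation, so it has no transversality at all. The transversality has to be created by the perturbation, which also creates the expansion that we must overcome. We deal with this by showing that, on an open and dense set, transversality holds with an \emph{exponent} which does not degenerate as $f$ approaches $L$. The tensor which measures it is essentially the derivative of the quadrilateral holonomy used in \cite{MP} to study rigidity of the same diffeomorphisms.

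\subsection{Some further questions}

\begin{enumerate}
\item {\it Are the exponents $C^k$ at every diffeomorphism close enough to $L$?}
\item {\it Is there an open set without domination on which distinct exponents are $C^\infty$?}
\item {\it Does Theorem~\ref{teo:main} extend to all dimensions? We use that the stable foliation is better than $C^2$, which is a feature of dimension three.}
\end{enumerate}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} introduces the holonomies, the inverse branches and the Markov operator. In Section~\ref{sec:transv} we prove that transversality is open and dense. Section~\ref{sec:high} contains the cancellation estimate and the resulting Sobolev bounds. In Section~\ref{sec:conv} we show that the iterates of the operator converge exponentially fast. Theorem~\ref{teo:main} and the formula for the derivative are proved in Section~\ref{sec:proof}.

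\section{Definitions and preliminary results}\label{sec:prelim}

\subsection{Conventions}

Passing to the inverse permutes the measures in (H) and changes the signs of the exponents. So we may assume that the non-real eigenvalues are expanding. We write $\T^3$ as the quotient of $\R^2\times\R$ by a lattice, in such a way that
$$
L(x^u,x^s)=(\Lambda x^u,\kappa x^s),\qquad \lambda^{-1}\Lambda\ \text{is a rotation},\qquad\lambda>1,\qquad|\kappa|=\lambda^{-2}.
$$
We call the two factors \emph{horizontal} and \emph{vertical}. A \emph{vertical pair} is a pair $(x,y)$ in $\R^3$ with $x^u=y^u$. Diffeomorphisms and their lifts are denoted by the same letter.

We fix $k\geq1$ and $\alpha=3/4$, and we let $\cU$ be a small ball around $L$ in the $C^{k+5}$ topology. The letter $\eps$ denotes a positive quantity which can be made as small as we wish by shrinking $\cU$, uniformly in all the other variables. It may change from one occurrence to the next. It occurs finitely many times, so $\cU$ can be fixed at the end. The constants $C$ do not depend on $f\in\cU$ or on the number of iterates.

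Let $\cN\cong\R^6$ be the space of symmetric bilinear maps $\R^2\times\R^2\to\R^2$, with the operator norm. For $M\in GL_2(\R)$ and $Q\in\cN$ put $M^*Q=M^{-1}Q(M\cdot,M\cdot)$, so that $(MM')^*=M'^*M^*$. The \emph{nonlinearity} of a diffeomorphism $\psi$ of $\R^2$ is $\nl\psi=(D\psi)^{-1}D^2\psi$. It satisfies
\begin{equation}\label{eq:chain}
\nl(\tilde\psi\circ\psi)=\nl\psi+(D\psi)^*\big((\nl\tilde\psi)\circ\psi\big).
\end{equation}

Let $\PP=\R/\pi\Z$ be the projective line and $v_\theta=(\cos\theta,\sin\theta)$. We define a covector $T(Q,\theta)$ on $\R^2$ and a number $q(Q)$ by
$$
T(Q,\theta)e=\det\big(v_\theta,Q(e,v_\theta)\big),\qquad q(Q)=\min_\theta|T(Q,\theta)|.
$$
The matrix $I+Q(e,\cdot)$ acts on $\PP$ by $\theta\mapsto\theta+T(Q,\theta)e+O(|e|^2)$. The function $q$ is Lipschitz. If $M\theta$ denotes the projective action, then
\begin{equation}\label{eq:equiv}
T(M^*Q,\theta)=\frac{|Mv_\theta|^2}{\det M}\,T(Q,M\theta)\circ M.
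\end{equation}

\subsection{Jets along the unstable leaves}

Let $h_f$ be the conjugacy close to the identity, $h_f\circ L=f\circ h_f$. It sends horizontal planes to unstable leaves and vertical lines to stable leaves. Each unstable leaf in $\R^3$ is the graph of a function on $\R^2$, with uniformly bounded derivatives of orders $1,2,3$. We use the horizontal projection as a chart on it.

Let $\zeta(x)$ be the horizontal coordinate of $h_f(x)$. In the charts, the restriction of $f$ to the leaf of $h_f(x)$ is a diffeomorphism $f_x$ of $\R^2$. We put
$$
A(x)=Df_x(\zeta(x)),\qquad N(x)=\nl f_x(\zeta(x)).
$$
These are functions on $\T^3$. We denote by $A^n(x)$, $n\in\Z$, the cocycle generated by $A$ over $L$. The measure $\hat\mu_f=(h_f^{-1})_*\mu_f$ is the equilibrium state for $L$ of a potential $V_f$. In the three cases of (H) we can take, respectively,
$$
V_f=-\log|\det A|,\qquad V_f=\log|\det Df|\circ h_f-\log|\det A|,\qquad V_f=0.
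$$
The exponents of $A$ with respect to $\hat\mu_f$ are $\chi_1$ and $\chi_2$.

\begin{lemma}\label{le:jets}
The functions $h_f-\mathrm{id}$, $A$, $N$, $V_f$, $\log|\det Df|\circ h_f$, and the first two derivatives of the unstable graph at $h_f(x)$, belong to $C^\alpha(\T^3)$. As elements of this space they are $C^{k+1}$ functions of $f\in\cU$, with bounded derivatives.
\end{lemma}

\begin{proof}
We use the implicit function theorem at $f=L$, as in \cite{KKPW,C}. The composition $(F,v)\mapsto F\circ(\mathrm{id}+v)$ is a $C^{k+1}$ map from $C^{k+3}\times C^\alpha$ to $C^\alpha$ (see \cite{LO}). Composition with $L$ and with $L^{-1}$ has norm at most $\lambda^\alpha$ and $\lambda^{2\alpha}$ on $C^\alpha$.

Write $h_f=\mathrm{id}+v$. The linearization of the conjugacy equation is $v\mapsto Lv-v\circ L$. It is inverted by geometric series of ratios $\lambda^{\alpha-1}$ and $\lambda^{2\alpha-2}$ on the two components.

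Let $S(x)$ and $W(x)$ be the first and second derivatives of the unstable graph at $h_f(x)$, and let $J=(I,S(x)):\R^2\to\R^3$. With the derivatives of $f=(f^u,f^s)$ evaluated at $h_f(x)$, we have
\begin{equation}\label{eq:AN}
A=Df^u\circ J,\qquad AN=D^2f^u(J,J)+\partial_sf^u\,W.
\end{equation}
The invariance of the leaves gives
$$
(S\circ L)A=Df^s\circ J,\qquad (W\circ L)(A,A)+(S\circ L)AN=D^2f^s(J,J)+\partial_sf^s\,W.
$$
At $f=L$ the linearizations in $S$ and $W$ are $S\mapsto(S\circ L)\Lambda-\kappa S$ and $W\mapsto(W\circ L)(\Lambda,\Lambda)-\kappa W$. They are inverted by series of ratios $\lambda^{2\alpha-3}$ and $\lambda^{2\alpha-4}$. We solve successively for $v$, $S$ and $W$. Each equation has only one small continuous solution, so we obtain the geometric objects. The remaining claims follow from \eqref{eq:AN}.
\end{proof}

For $f=L$ we have $A=\Lambda$, $N=0$, and $V_f$ is constant. In particular the singular values of $A^n(x)$ lie between $\lambda^{n-\eps|n|}$ and $\lambda^{n+\eps|n|}$.

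\subsection{The stable holonomies}

The stable line field is the invariant section of a fiber contraction of rate about $\lambda^{-3}$, over the map $f^{-1}$, whose inverse has Lipschitz constant about $\lambda$. The $C^r$ section theorem \cite{HPS} gives class $C^r$ when the first number times the $r$-th power of the second is less than one. So the stable line field is uniformly $C^{5/2}$.

For a vertical pair, let $\Hol_{x,y}$ be the stable holonomy from the leaf of $h_f(x)$ to the leaf of $h_f(y)$, written in the charts. Put $H(x,y)=D\Hol_{x,y}(\zeta(x))$. Then
$$
H(y,y')H(x,y)=H(x,y'),\qquad A(y)H(x,y)=H(Lx,Ly)A(x).
$$
For $|x-y|\leq\lambda^2$ the map $\Hol_{x,y}$ is uniformly $C^{5/2}$ and $C^0$ close to the identity. By interpolation it is $C^2$ close to the identity.

The 2-jet of $\Hol_{x,y}$ at $\zeta(x)$ is a smooth function of the 2-jets of the two leaves and of the 2-jet of the flow along the stable line field, taken at the time which joins $h_f(x)$ to $h_f(y)$. This time is $O(|x-y|^\alpha)$. Hence Lemma~\ref{le:jets} gives
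\begin{equation}\label{eq:holsmall}
\|H(x,y)-I\|+|\nl\Hol_{x,y}(\zeta(x))|\leq C|x-y|^\alpha.
\end{equation}

\begin{lemma}\label{le:hol}
On the vertical pairs with $|x-y|\leq\lambda^2$, the function $H$ is $\alpha/2$-H\"older, and it is a $C^{k+1}$ function of $f$ in this norm. The derivatives of $H(x,y)-I$ with respect to $f$, of orders $0$ to $k+1$, are $O(|x-y|^\alpha)$.
\end{lemma}

\begin{proof}
By \eqref{eq:holsmall}, $H(x,y)=\lim A^n(y)^{-1}A^n(x)$. Thus
$$
H(x,y)-I=\sum_{n\geq0}A^{n+1}(y)^{-1}\big(A(L^nx)-A(L^ny)\big)A^n(x).
$$
By Lemma~\ref{le:jets} and the Leibniz rule, the $n$-th term and its first $k+1$ derivatives in $f$ are bounded by $C\lambda^{\eps n}\lambda^{-2\alpha n}|x-y|^\alpha$. If the pair moves by a distance $\delta$, they change by at most $C\lambda^{\eps n}(\lambda^n\delta)^\alpha$. The geometric mean of the two bounds is at most $C\lambda^{\eps n-\alpha n/2}\delta^{\alpha/2}$, which is summable.
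\end{proof}

For a vertical pair define $B(x,y)=\sum_{j\in\Z}B_j(x,y)\in\cN$, where
\begin{align*}
B_j(x,y)&=A^j(x)^*N(L^jx)-\big(A^j(y)H(x,y)\big)^*N(L^jy)\\
&=A^j(x)^*\big[N(L^jx)-H(L^jx,L^jy)^*N(L^jy)\big].
\end{align*}
We use the first expression for $j<0$ and the second one for $j\geq0$. For $|x-y|\leq\lambda^2$, Lemmas~\ref{le:jets} and~\ref{le:hol} show that $B_j$ and its first two derivatives in $f$ are bounded by $C\lambda^{-|j|+\eps|j|}$ if $j<0$, and by $C\lambda^{j-2\alpha j+\eps j}$ if $j\geq0$. So $B$ is continuous on these pairs, and it is a $C^1$ function of $f$ in the uniform norm. Shifting the index we get
\begin{equation}\label{eq:Bscale}
B(x,y)=A^{-j}(x)^*B(L^{-j}x,L^{-j}y).
\end{equation}

\subsection{The inverse branches}

Fix a Markov partition for $L$ with small rectangles \cite{Bow}, and let $\Sigma^+$ be the associated one-sided subshift. It is mixing, and the number of admissible words of length $n$ is comparable to $\lambda^{2n}$. We denote cylinders by $[w]$. We use the distance $d(\xi,\eta)=\lambda^{-n/4}$, where $n\geq0$ is the first index at which $\xi$ and $\eta$ differ. All sums over words run over the admissible ones.

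Lift the rectangles to sets $U_i\times S_i\subset\R^2\times\R$ of diameter less than one, and choose $s_i$ in the interior of $S_i$. A sequence $\xi\in\Sigma^+$ determines a point $u(\xi)\in U_{\xi_0}$. We put
$$
x(\xi)=(u(\xi),s_{\xi_0}),\qquad z(\xi)=\zeta(x(\xi)).
$$
Let $w$ be a word of length $n$ such that $wi$ is admissible. There is an affine lift $L_w$ of $L^n$ such that, for all $\xi\in[i]$,
$$
y_w(\xi):=L_w\,x(w\xi)=(u(\xi),s_w),
$$
where $s_w\in S_i$ does not depend on $\xi$. The dependence on $i$ is omitted from the notation. By the Markov property the sets $\kappa^nS_{w_0}$, translated by $L_w$, have disjoint interiors. Therefore
\begin{equation}\label{eq:sep}
|s_w-s_{w'}|\geq C^{-1}\lambda^{-2n}\quad\text{for distinct words $w,w'$ of length $n$.}
\end{equation}

Consider the vertical translation by $s_w-s_i$ followed by $L_w^{-1}$. It sends the plane $\R^2\times\{s_i\}$ to the plane $\R^2\times\{s_{w_0}\}$. Conjugating by $h_f$ and using the charts we get a diffeomorphism $\psi_w$ of $\R^2$. It is the holonomy $\Hol_{x(\xi),y_w(\xi)}$ followed by a lift of $f^{-n}$. We have $\psi_{vw}=\psi_v\circ\psi_w$ and $\psi_w(z(\xi))=z(w\xi)$. We put
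\begin{equation}\label{eq:M}
M_w(\xi)=D\psi_w(z(\xi))=A^n(x(w\xi))^{-1}H(x(\xi),y_w(\xi)),
\end{equation}
and we denote by $g_w(\xi)$ the action of $M_w(\xi)$ on $\PP$.

Since $h_f$ is close to the identity, there are discs $D_i$, independent of $f$, inside the sets $\zeta(\operatorname{int}U_i\times\{s_i\})$. The Markov property implies that, for words $w$ with a given length and a given first letter,
\begin{equation}\label{eq:tiles}
\text{the sets }\psi_w(D_i)\subset z([wi])\text{ are pairwise disjoint.}
\end{equation}

\begin{lemma}\label{le:branches}
Let $w,w'$ be words of length $n$ which can precede $\xi$.
\begin{enumerate}
\item The singular values of $D\psi_w$ lie between $\lambda^{-n-\eps n}$ and $\lambda^{-n+\eps n}$. We have $|\nl\psi_w|\leq\eps$, and $\nl\psi_w$ is $1/2$-H\"older with constant $C$. Consequently, for bounded $e$,
\begin{equation}\label{eq:taylor}
D\psi_w(z)^{-1}D\psi_w(z+e)=I+\nl\psi_w(z)(e,\cdot)+O(|e|^{3/2}).
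\end{equation}
\item $\nl\psi_w(z(\xi))$ is continuous in $(f,\xi)$. With $x=x(\xi)$, $y=y_w(\xi)$, $y'=y_{w'}(\xi)$,
$$
\nl\psi_{w'}(z(\xi))-\nl\psi_w(z(\xi))=H(x,y)^*B(y,y')+O(\lambda^{-n+\eps n}).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Part (1).} For a letter $a$, the map $\psi_a$ is uniformly $C^{5/2}$, with $\|D\psi_a-\Lambda^{-1}\|+\|D^2\psi_a\|\leq\eps$. This gives the singular values. By \eqref{eq:chain}, $\nl\psi_w$ is a sum of terms $(D\psi_v)^*(\nl\psi_a\circ\psi_v)$, where $v$ consists of the last $j<n$ letters of $w$ and $a$ is the preceding letter. Such a term has norm at most $\eps\lambda^{-j+\eps j}$, so $|\nl\psi_w|\leq\eps$. It follows that $D\psi_v(z)^{-1}D\psi_v(z')=I+O(|z-z'|)$ locally. Then the same term has H\"older constant at most $C\lambda^{-j+\eps j}$, and we sum again. Integrating along a segment we obtain \eqref{eq:taylor}.

{\bf Part (2).} For every $m\geq0$, up to a translation, $\psi_w=f^{-(n+m)}\circ\Hol_{L^mx,L^my}\circ f^m$ in the charts. We apply \eqref{eq:chain} to this composition, and to $f^{-j}\circ f^j=\mathrm{id}$. We get
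$$
\nl\psi_w(z(\xi))=\sum_{j=0}^{m-1}B_j(x,y)-\sum_{j=-n}^{-1}\big(A^j(y)H(x,y)\big)^*N(L^jy)+A^m(x)^*\nl\Hol_{L^mx,L^my},
$$
the last nonlinearity being evaluated at $\zeta(L^mx)$. By \eqref{eq:holsmall} the last term is $O(\lambda^{m-2\alpha m+\eps m})$, so it disappears as $m\to\infty$. The resulting series is continuous in $(f,\xi)$. Subtracting the series for $w'$ and for $w$ we obtain $H(x,y)^*\sum_{j\geq-n}B_j(y,y')$, and the claim follows.
\end{proof}

\subsection{The Markov operator}

We recall the following facts from the thermodynamic formalism \cite{Bow,PP}. The equilibrium state of a potential $V\in C^\alpha(\T^3)$ induces a measure $\mu^+$ on $\Sigma^+$. There are positive Lipschitz functions $p_a$ with $\sum_ap_a(\xi)=1$, such that
$$
\int\sum_ap_a(\xi)G(a\xi)\,d\mu^+=\int G\,d\mu^+\quad\text{for continuous }G.
$$
They depend analytically on $V$ in the Lipschitz norm. The integral of a function $G\in C^\alpha(\T^3)$ against the equilibrium state is analytic in $(V,G)$. The reduction to $\Sigma^+$ halves the H\"older exponent, and our distance $d$ allows for this.

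Define $p_w$ by $p_{aw}(\xi)=p_a(w\xi)p_w(\xi)$. For a constant potential $p_w$ is comparable to $\lambda^{-2|w|}$. So for $V=V_f$, $|w|=n$ and $\xi_0=\eta_0$ we have
\begin{equation}\label{eq:gibbs}
p_w(\xi)\leq C\lambda^{-2n+\eps n},\qquad|p_w(\eta)-p_w(\xi)|\leq Cp_w(\xi)\,d(\xi,\eta).
\end{equation}
By \eqref{eq:M} and Lemmas~\ref{le:jets} and~\ref{le:hol},
\begin{equation}\label{eq:smoothdata}
f\mapsto(p_a,M_a)\ \text{is $C^{k+1}$ from $\cU$ to the Lipschitz functions of $\xi$.}
\end{equation}

The Markov operator $P=P_f$ acts on continuous real functions on $\Sigma^+\times\PP$, and its iterates are
$$
P^n\varphi(\xi,\theta)=\sum_{|w|=n}p_w(\xi)\,\varphi\big(w\xi,g_w(\xi)\theta\big).
$$
For integers $s$ we use the Sobolev spaces $H^s(\PP)$ and we put
$$
|\varphi|_s=\sup_\xi\|\varphi(\xi,\cdot)\|_{H^s},\qquad[\varphi]_s=\sup_{\xi\neq\eta}\frac{\|\varphi(\xi,\cdot)-\varphi(\eta,\cdot)\|_{H^s}}{d(\xi,\eta)},\qquad\|\varphi\|_s=|\varphi|_s+[\varphi]_{s-1}.
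$$
The last norm is used for $s\geq1$, and it controls the uniform norm $\|\varphi\|_\infty$. We fix $s_0=2k+3$.

\begin{lemma}\label{le:crude}
For $0\leq s\leq s_0+1$ we have $|P^n\varphi|_s\leq C\lambda^{\eps n}|\varphi|_s$. If moreover $s\geq1$, then
$$
[P^n\varphi]_{s-1}\leq C\lambda^{\eps n}\big(\lambda^{-n/4}[\varphi]_{s-1}+|\varphi|_s\big).
$$
\end{lemma}

\begin{proof}
The ratio of the singular values of $M_w$ is at most $\lambda^{\eps n}$. So $g_w(\xi)^{\pm1}$ have derivatives of bounded order $O(\lambda^{\eps n})$, and composition with $g_w(\xi)$ has norm at most $C\lambda^{\eps n}$ on $H^s$. This gives the first bound, and also the second one for pairs with $\xi_0\neq\eta_0$.

If $\xi_0=\eta_0$, we replace $\xi$ by $\eta$ successively in $p_w$, in the first argument of $\varphi$, and in $g_w$. For the first change we use \eqref{eq:gibbs}. For the second we use $d(w\xi,w\eta)=\lambda^{-n/4}d(\xi,\eta)$. For the third, Lemma~\ref{le:branches} gives $M_w(\xi)^{-1}M_w(\eta)=I+O(\eps\,d(\xi,\eta))$. Differentiating along the segment which joins $I$ to this matrix costs one derivative of $\varphi$ and gains the factor $d(\xi,\eta)$.
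\end{proof}

\section{Transversality is open and dense}\label{sec:transv}

Put $T_w(\xi,\theta)=T(\nl\psi_w(z(\xi)),\theta)$. By \eqref{eq:taylor}, this is the speed at which the branch $w$ turns the direction $\theta$ when the base point moves. We measure the concentration of these covectors by
$$
\mm(n,\rho)=\sup_{\xi,\theta,c}\ \sum\big\{p_w(\xi):\ |w|=n,\ |T_w(\xi,\theta)-c|\leq\rho\big\},
$$
where $c$ ranges over all covectors. We define
$$
\cT_m=\big\{f\in\cU:\ \mm(m,\lambda^{-m/2})<\lambda^{-m/100}\big\},\qquad m\geq1.
$$
We call $f$ \emph{transversal} if it belongs to some $\cT_m$. The time $m$ may be very large, but the exponent $1/100$ is fixed.

By \eqref{eq:chain} and \eqref{eq:equiv}, for a word $u$ of length $m$,
\begin{equation}\label{eq:rec}
T_{vu}(\xi,\theta)=T_u(\xi,\theta)+T_v\big(u\xi,g_u(\xi)\theta\big)\circ G_u.
\end{equation}
Here the matrix $G_u$ depends only on $u,\xi,\theta$, and its singular values lie between $\lambda^{-m-\eps m}$ and $\lambda^{-m+\eps m}$.

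\begin{lemma}\label{le:open}
The set $\cT_m$ is open. There is $C_m$ such that for $f\in\cT_m$ and $\rho\geq\lambda^{-2n}$ we have $\mm(n,\rho)\leq C_m\rho^{1/200}$.
\end{lemma}

\begin{proof}
The sum defining $\mm$ is upper semicontinuous in $(f,\xi,\theta,c)$, and $(\xi,\theta,c)$ can be restricted to a compact set. So $\cT_m$ is open.

Let $\rho\leq\frac12\lambda^{-m/2}$. Since $|T_v|\leq\eps$, the last term of \eqref{eq:rec} has norm at most $\frac12\lambda^{-m/2}$. If $|T_{vu}-c|\leq\rho$, then $|T_u-c|\leq\lambda^{-m/2}$. Moreover, once $u$ is given, $T_v$ is confined to a ball of radius $\rho\lambda^{2m}$. Therefore
$$
\mm(n+m,\rho)\leq\lambda^{-m/100}\,\mm(n,\rho\lambda^{2m}).
$$
Now let $\lambda^{-2n}\leq\rho\leq1/2$, and let $j$ be the largest integer with $\rho\lambda^{2mj}\leq1/2$. Then $jm\leq n$, and we can apply the inequality $j$ times. We get $\mm(n,\rho)\leq\lambda^{-jm/100}\leq(2\lambda^{2m}\rho)^{1/200}$. For $\rho>1/2$ there is nothing to prove.
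\end{proof}

Let $\cK$ be the set of vertical pairs with $1\leq|x-y|\leq\lambda^2$. It is compact modulo the lattice.

\begin{lemma}\label{le:family}
There are smooth divergence free vector fields $X_1,\dots,X_d$ and $\delta>0$ with the following property, if $\cU$ is small enough. Let $f\in\cU$, and let $f_\tau=\phi^{X_1}_{\tau_1}\circ\dots\circ\phi^{X_d}_{\tau_d}\circ f$, where $\phi^X$ is the flow of $X$. Then for every $(x,y)\in\cK$ and $\rho>0$,
$$
\operatorname{Leb}\big\{|\tau|\leq\delta:\ q\big(B_{f_\tau}(x,y)\big)\leq\rho\big\}\leq C\rho.
$$
\end{lemma}

\begin{proof}
{\bf Step 1: The first variation at $L$.} Consider the curve $\phi^X_t\circ L$, and let $Q_X\in\cN$ be the horizontal Hessian of the horizontal component $X^u$. At $t=0$ the quantities $D^2f$, $\partial_sf^u$, $W$ and $N$ vanish. So \eqref{eq:AN} shows that the derivative of $N$ is $\Lambda^*(Q_X\circ L)$, and the derivative of $B(x,y)$ is
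$$
\mathcal S_{x,y}(X)=\sum_{j\in\Z}(\Lambda^j)^*\big[Q_X(L^jx)-Q_X(L^jy)\big].
$$

{\bf Step 2: The map $\mathcal S_{x,y}$ is onto $\cN$.} Suppose that a linear form $\omega$ on $\cN$ annihilates $\mathcal S_{x,y}(X)$ for all smooth divergence free $X$.

The characteristic polynomial of $L$ is irreducible. Hence the vertical lines are injectively immersed in $\T^3$, and no nonconstant character is constant along them. So every trigonometric polynomial $\T^3\to\R^2$ is the horizontal component of a divergence free field. Also $\mathcal S_{x,y}$ is continuous in $X^u$ for the $C^3$ topology. We conclude that $\omega(\mathcal S_{x,y}(X))=0$ for every smooth $X^u$.

The points $x$ and $y$ are distinct in $\T^3$ and lie on the same stable line, so they are not both periodic. By symmetry assume that $x$ is not periodic. If this line is not periodic, it contains no iterates of $x$ or $y$ other than $x$ and $y$. If it is periodic, the iterates which lie on it accumulate, in the topology of the line, only at its periodic point. In both cases there is a vertical segment $I=\{x+(0,t):|t|\leq t_0\}$ which contains no iterate of $x$ or $y$ other than the point $x$.

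Let $Q\in\cN$. Take $Y:\R^2\to\R^2$ smooth with compact support and $D^2Y(0)=Q$. Take a bump function $\beta$ supported in $[-t_0,t_0]$, with $\beta(0)=1$. For small $\rho$ define $X^u$ on a thin tube around $I$ by
$$
X^u(x+(u,t))=\rho^2Y(u/\rho)\beta(t),
$$
and by zero elsewhere. Then $Q_X$ is bounded and Lipschitz along vertical lines, uniformly in $\rho$. So the $j$-th term of $\mathcal S_{x,y}(X)$ is $O(\lambda^{-|j|})$. As $\rho\to0$, $Q_X$ tends to zero at every point outside $I$, while $Q_X(x)=Q$.

By dominated convergence only the iterates equal to $x$ contribute to the limit. These are $x$ itself and at most one point $L^jy$, with $j\neq0$. So either $\omega=0$ or $\omega=\omega\circ(\Lambda^j)^*$. But $(\Lambda^j)^*$ is $\lambda^j$ times an isometry of $\cN$, hence $\omega=0$ in both cases.

{\bf Step 3: The estimate of the measure.} By compactness there are $X_1,\dots,X_d$ such that the induced maps $\mathcal S_{x,y}:\R^d\to\cN$ are onto for all pairs in $\cK$, with uniformly bounded right inverses. The map $(\tau,f)\mapsto B_{f_\tau}$ is $C^1$ in the uniform norm on $\cK$. So for $\delta$ and $\cU$ small, $\partial_\tau B_{f_\tau}(x,y)$ is uniformly close to $\mathcal S_{x,y}$. Then $\tau\mapsto B_{f_\tau}(x,y)$ is uniformly bi-Lipschitz on each six-dimensional slice of the ball orthogonal to $\ker\mathcal S_{x,y}$.

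By the Fubini theorem it remains to see that $\{|Q|\leq C,\ q(Q)\leq\rho\}$ has measure $O(\rho)$ for $\rho\leq1$. For each $\theta$ the linear map $Q\mapsto T(Q,\theta)$ is onto a plane, so $\{|Q|\leq C,\ |T(Q,\theta)|\leq C\rho\}$ has measure $O(\rho^2)$. It is enough to consider $O(1/\rho)$ values of $\theta$.
\end{proof}

\begin{prop}\label{p:dense}
For every $f\in\cU$ there are arbitrarily small $\tau$ such that $f_\tau$ is transversal.
\end{prop}

\begin{proof}
Fix $0<\delta'\leq\delta$ such that $f_\tau\in\cU$ for $|\tau|\leq\delta'$, and let $n$ be large.

{\bf Step 1: Choice of the parameter.} For each word $u$ of length $n$ fix $\xi_u\in[u]$. Consider the triples $(u,v,v')$, where $v$ and $v'$ have length $3n$ and can precede $u$. There are at most $C\lambda^{14n}$ of them. Put $y=y_v(\xi_u)$ and $y'=y_{v'}(\xi_u)$; these points do not depend on $\tau$. If $|y-y'|\geq\lambda^{-n/3}$, choose $0\leq j\leq n/6+1$ such that $(L^{-j}y,L^{-j}y')\in\cK$. We call the triple \emph{bad} for $\tau$ if
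$$
|y-y'|<\lambda^{-n/3}\qquad\text{or}\qquad q\big(B_{f_\tau}(L^{-j}y,L^{-j}y')\big)\leq\lambda^{-n/7}.
$$
By \eqref{eq:sep}, at most $C\lambda^{14n-n/3}$ triples are of the first kind. By Lemma~\ref{le:family}, the integral over $|\tau|\leq\delta'$ of the number of triples of the second kind is at most $C\lambda^{14n-n/7}$. So for $n$ large there is $|\tau|\leq\delta'$ with at most $\lambda^{14n-n/8}$ bad triples. We fix it, and from now on all the objects refer to $f_\tau$.

{\bf Step 2: Concentration produces bad triples.} Fix $\xi,\theta,c$. For a word $u$ of length $n$, let $\mathcal W_u$ be the set of words $v$ of length $3n$ with $|T_{vu}(\xi,\theta)-c|\leq\lambda^{-2n}$. If $v,v'\in\mathcal W_u$, then \eqref{eq:rec} gives
$$
q\big(\nl\psi_{v'}(z(u\xi))-\nl\psi_v(z(u\xi))\big)\leq2\lambda^{-n+\eps n}.
$$
We have $|z(u\xi)-z(\xi_u)|\leq C\lambda^{-n+\eps n}$. By the two parts of Lemma~\ref{le:branches} and by \eqref{eq:equiv},
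$$
q(B(y,y'))\leq C\lambda^{-n/2+\eps n}\leq\lambda^{-n/3}.
$$
If $|y-y'|\geq\lambda^{-n/3}$, then \eqref{eq:Bscale} and \eqref{eq:equiv} give
$$
q\big(B(L^{-j}y,L^{-j}y')\big)\leq\lambda^{j+\eps j-n/3}\leq\lambda^{-n/7}.
$$
So the triple $(u,v,v')$ is bad in every case.

{\bf Step 3: Conclusion.} By the Cauchy-Schwarz inequality and \eqref{eq:gibbs},
$$
\Big(\sum_up_u(\xi)\sum_{v\in\mathcal W_u}p_v(u\xi)\Big)^2\leq\sum_u\sum_{v,v'\in\mathcal W_u}p_u(\xi)p_v(u\xi)p_{v'}(u\xi)\leq C\lambda^{-n/8+\eps n}\leq\lambda^{-n/9}.
$$
Thus $\mm(4n,\lambda^{-2n})\leq\lambda^{-n/18}$, and $f_\tau\in\cT_{4n}$.
\end{proof}

\section{Cancellation at high frequencies}\label{sec:high}

In this section $f\in\cT_m$, and the constants $C$ may depend on $m$. The \emph{frequencies} of $\varphi$ are the integers $j$ in its expansion $\sum_j\varphi_j(\xi)e^{2ij\theta}$. We put $\gamma=1/5000$. It is essential that the exponents below do not depend on $m$.

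\begin{prop}\label{p:cancel}
Let $K=\lambda^n$, and suppose that the frequencies of $\varphi$ satisfy $K^{0.99}\leq|j|\leq K^{1.01}$. Then
$$
|P^{10n}\varphi|_0\leq CK^{-\gamma}\big(|\varphi|_0+K^{-1}[\varphi]_0\big).
$$
\end{prop}

\begin{proof}
We may assume that $n$ is large and that $|\varphi|_0+K^{-1}[\varphi]_0\leq1$. We write $\|\cdot\|$ for the norm of $L^2(\PP)$, and $F=P^{8n}\varphi$. The idea is to approximate $F$ on each small cylinder by a smooth function on a disc, in which different branches oscillate in different directions.

{\bf Step 1: A smooth model for $F$.} Let $c$ be a word of length $\lceil3n/4\rceil$, and fix $\xi_c\in[c]$. The set $z([c])$ has diameter at most $\ell:=K^{-3/4+\eps}$. For $|w|=8n$ and $e\in\R^2$ put
$$
p_w=p_w(\xi_c),\qquad T_w(\theta)=T_w(\xi_c,\theta),\qquad\Phi_w(e,\theta)=\theta+T_w(\theta)e,
$$
$$
b_w(\theta)=\varphi\big(w\xi_c,g_w(\xi_c)\theta\big),\qquad F_c(e,\theta)=\sum_{|w|=8n}p_w\,b_w(\Phi_w(e,\theta)).
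$$
The $T_w$ are trigonometric polynomials of degree two with bounded coefficients. So for $|e|\leq2\ell$ the map $\Phi_w(e,\cdot)$ is $C^1$ close to the identity.

Let $a_w$ be the primitive of $\varphi(w\xi_c,\cdot)$ with zero mean, composed with $g_w(\xi_c)$. Let $r_w$ be the reciprocal of the derivative of $g_w(\xi_c)$. Then $b_w=r_wa_w'$, and the assumption on the frequencies gives
\begin{equation}\label{eq:bw}
\|b_w\|+\|r_w\|_{C^1}\leq CK^\eps,\qquad\|b_w'\|\leq CK^{1.01+\eps},\qquad\|a_w\|\leq CK^{-0.99+\eps}.
\end{equation}

We claim that for $\eta\in[c]$ and $e=z(\eta)-z(\xi_c)$,
\begin{equation}\label{eq:model}
\|F(\eta,\cdot)-F_c(e,\cdot)\|\leq CK^{-1/10}.
\end{equation}
Replacing $p_w(\eta)$ by $p_w$ costs $CK^{-3/16+\eps}$, by \eqref{eq:gibbs}. Replacing $w\eta$ by $w\xi_c$ in the first argument of $\varphi$ costs $CK^{-2+\eps}[\varphi]_0\leq CK^{-1+\eps}$. The remaining function is $\sum p_w\,b_w\circ G_w$, where $G_w=g_w(\xi_c)^{-1}g_w(\eta)$. By \eqref{eq:taylor}, $G_w$ is $C^1$ close to the identity and $|G_w-\Phi_w(e,\cdot)|\leq C\ell^{3/2}$. Interpolating linearly between these two circle diffeomorphisms, we see that the last error is at most $C\ell^{3/2}\max\|b_w'\|\leq CK^{-0.115+\eps}$. This proves \eqref{eq:model}.

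{\bf Step 2: The remaining iterates average over the disc.} For every $\xi$,
$$
\|P^{2n}F(\xi,\cdot)\|^2\leq CK^\eps\sum_{|u|=2n}p_u(\xi)\|F(u\xi,\cdot)\|^2.
$$
Suppose that $u$ begins with $c$, and let $\Omega_u=\psi_u(D_{\xi_0})-z(\xi_c)$. By \eqref{eq:tiles} these are disjoint subsets of the disc $|e|\leq\ell$. Their areas are at least $C^{-1}K^{-4-\eps}$, so $p_u(\xi)\leq CK^\eps\operatorname{area}(\Omega_u)$.

Each point of $\Omega_u$ is within $CK^{-2+\eps}$ of $z(u\xi)-z(\xi_c)$. By \eqref{eq:bw}, $e\mapsto F_c(e,\cdot)\in L^2$ has Lipschitz constant at most $CK^{1.01+\eps}$. Together with \eqref{eq:model} this gives
$$
\|F(u\xi,\cdot)\|^2\leq2\|F_c(e,\cdot)\|^2+CK^{-1/5}\quad\text{for all }e\in\Omega_u.
$$
We average over $\Omega_u$ and we sum over $u$. There are at most $CK^{3/2}\leq CK^\eps\ell^{-2}$ words $c$. Let $\vartheta:\R^2\to[0,1]$ be a smooth radial function, equal to one on the unit disc and supported in the disc of radius two. We obtain
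\begin{equation}\label{eq:reduce}
|P^{10n}\varphi|_0^2\leq CK^\eps\big(\max_cI_c+K^{-1/5}\big),\qquad I_c=\ell^{-2}\iint\vartheta(e/\ell)F_c(e,\theta)^2\,de\,d\theta.
\end{equation}

{\bf Step 3: Pairs of branches which are not transversal.} We expand the square in $I_c$ as a sum over pairs $w,w'$. Let $\rho=K^{-1/10}$ and $\Delta(\theta)=T_w(\theta)-T_{w'}(\theta)$. We split each integral using the factors $\vartheta(\Delta/\rho)$ and $1-\vartheta(\Delta/\rho)$.

For fixed $w$ and $\theta$ we have $\sum_{w'}p_{w'}\vartheta(\Delta/\rho)\leq\mm(8n,2\rho)$. Using $2|xy|\leq x^2+y^2$ and Lemma~\ref{le:open}, the total contribution of the first factor is at most
$$
C\,\mm(8n,2\rho)\max_w\|b_w\|^2\leq CK^{-1/2000+\eps}.
$$

{\bf Step 4: Transversal pairs.} On the support of the second factor we have $|\Delta|\geq\rho$. Let $E(\theta)$ be the vector dual to $\Delta/|\Delta|^2$, so that $\Delta E=1$. Consider the vector field
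$$
Z_0=E\cdot\nabla_e-\frac{T_{w'}E}{\partial_\theta\Phi_{w'}}\,\partial_\theta .
$$
Then $Z_0\Phi_{w'}=0$ and
$$
Z_0\Phi_w=1+(T_{w'}E)\Big(1-\frac{\partial_\theta\Phi_w}{\partial_\theta\Phi_{w'}}\Big)=1+O(\ell/\rho).
$$
So $Z=Z_0/(Z_0\Phi_w)$ satisfies $Z\Phi_w=1$ and $Z\Phi_{w'}=0$. It has size $O(\rho^{-1})$, and its first derivatives are $O(\rho^{-2})$. We have
$$
(b_w\circ\Phi_w)(b_{w'}\circ\Phi_{w'})=(r_w\circ\Phi_w)\,Z\big[(a_w\circ\Phi_w)(b_{w'}\circ\Phi_{w'})\big].
$$
We integrate by parts. The divergence of $\vartheta(e/\ell)(1-\vartheta(\Delta/\rho))(r_w\circ\Phi_w)Z$ is bounded by $CK^\eps(\ell^{-1}\rho^{-1}+\rho^{-2})\leq CK^{0.85+\eps}$. By \eqref{eq:bw}, the total contribution of the second factor is at most
$$
CK^{0.85+\eps}\max_{w,w'}\|a_w\|\,\|b_{w'}\|\leq CK^{-0.14+\eps}.
$$

Thus $I_c\leq CK^{-1/2000+\eps}$, and \eqref{eq:reduce} gives $|P^{10n}\varphi|_0\leq CK^{-1/4000+\eps}\leq CK^{-\gamma}$.
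\end{proof}

Next we show that this fixed gain overcomes the growth $\lambda^{\eps n}$ in Lemma~\ref{le:crude}.

\begin{prop}\label{p:LY}
There is $\sigma>0$ such that for $f\in\cT_m$, $1\leq s\leq s_0$ and $t\geq0$,
\begin{equation}\label{eq:LY}
\|P^t\varphi\|_s\leq C\lambda^{-\sigma t}\|\varphi\|_{s+1}+C\max_{0\leq j\leq t}\lambda^{-\sigma(t-j)}\|P^j\varphi\|_\infty .
\end{equation}
In particular $\|P^t\varphi\|_s\leq C\lambda^{-\sigma t}\|\varphi\|_{s+1}+C\|\varphi\|_\infty\leq C\|\varphi\|_{s+1}$.
\end{prop}

\begin{proof}
Let $b=\gamma/(2s_0)$, and let $\Pi_n$ be the projection to the frequencies $\lambda^n\leq|j|<\lambda^{n+1}$.

{\bf Step 1: One block of frequencies.} We claim that
\begin{equation}\label{eq:block}
|\Pi_nP^{10n}\varphi|_s\leq C\lambda^{-bn/2}\|\varphi\|_s.
\end{equation}
Let $K=\lambda^n$. Write $\varphi=\varphi_-+\varphi_0+\varphi_+$, according to whether $|j|$ is below, inside or above the interval $[K^{1-b},K^{1+b}]$. By Lemma~\ref{le:crude},
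\begin{align*}
|\Pi_nP^{10n}\varphi_-|_s&\leq CK^{-1}|P^{10n}\varphi_-|_{s+1}\leq CK^{-b+\eps}|\varphi|_s,\\
|\Pi_nP^{10n}\varphi_+|_s&\leq CK^{s}|P^{10n}\varphi_+|_0\leq CK^{-bs+\eps}|\varphi|_s.
\end{align*}
Also $|\varphi_0|_0+K^{-1}[\varphi_0]_0\leq CK^{-s+bs}\|\varphi\|_s$. So Proposition~\ref{p:cancel} gives $|\Pi_nP^{10n}\varphi_0|_s\leq CK^{bs-\gamma}\|\varphi\|_s$. This proves \eqref{eq:block}.

{\bf Step 2: Summing the blocks.} Assume that $\|\varphi\|_{s+1}<\infty$, and put $x_t=|P^t\varphi|_s$ and $y_t=[P^t\varphi]_{s-1}$. Fix an integer $n_0$. The frequencies below $\lambda^{n_0}$ are controlled by the uniform norm. To the blocks with $n_0\leq n\leq t/10$ we apply \eqref{eq:block}, with $P^{t-10n}\varphi$ in place of $\varphi$. The higher blocks are controlled by $\lambda^{-t/10}|P^t\varphi|_{s+1}$. We get
\begin{multline}\label{eq:xt}
x_t\leq C\lambda^{sn_0}\|P^t\varphi\|_\infty+C\sum_{n_0\leq n\leq t/10}\lambda^{-bn/2}(x_{t-10n}+y_{t-10n})\\
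+C\lambda^{-t/20}|\varphi|_{s+1},
\end{multline}
with $C$ independent of $n_0$. By Lemma~\ref{le:crude} there is $t_0$ such that $y_{t+t_0}\leq\lambda^{-t_0/8}y_t+Cx_t$ for all $t$. Iterating,
\begin{equation}\label{eq:yt}
y_t\leq C\lambda^{-t/8}\|\varphi\|_s+C\sum_{j\leq t}\lambda^{-(t-j)/8}x_j.
\end{equation}

Let $\sigma=b/40$. Let $X$, $Y$ and $U$ be the maxima over $j\leq t$ of $\lambda^{\sigma j}x_j$, $\lambda^{\sigma j}y_j$ and $\lambda^{\sigma j}\|P^j\varphi\|_\infty$. They are finite. From \eqref{eq:xt} and \eqref{eq:yt},
$$
X\leq C\lambda^{sn_0}U+C\lambda^{-bn_0/4}(X+Y)+C\|\varphi\|_{s+1},\qquad Y\leq C\|\varphi\|_s+CX.
$$
For a large $n_0$, independent of $t$ and of $f\in\cT_m$, the middle term is absorbed. So $X+Y\leq C\|\varphi\|_{s+1}+CU$, which implies \eqref{eq:LY}.
\end{proof}

\section{Convergence of the iterates}\label{sec:conv}

The eigenvalues of $A(0)$ are not real. We say that $f$ is \emph{irrational} if their argument is not a rational multiple of $\pi$. A probability $\nu$ on $\Sigma^+\times\PP$ is \emph{stationary} if $\nu(P\varphi)=\nu(\varphi)$ for all $\varphi$; such measures always exist. We write $\osc\varphi=\max\varphi-\min\varphi$.

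\begin{lemma}\label{le:mix}
If $f$ is transversal and irrational, then $\osc(P^t\varphi)\to0$ for every continuous $\varphi$.
\end{lemma}

\begin{proof}
Let $\nu$ be a stationary measure, and let $F_w(\xi,\theta)=(w\xi,g_w(\xi)\theta)$.

{\bf Step 1: The measure $\nu$ has full support.} The support is closed and invariant under all the maps $F_w$. The coding is finite-to-one, so the fixed point $0$ is coded by a periodic sequence. Let $\xi^*=w\xi^*$ be its future. By \eqref{eq:M} and the equivariance of $H$, the matrix $M_w(\xi^*)$ is conjugate to $A(0)^{-|w|}$. So $g_w(\xi^*)$ is minimal on $\PP$.

By mixing, some image of a point of the support lies over $[w_0]$. Applying $F_w$ repeatedly we see that the support meets $\{\xi^*\}\times\PP$. Then it contains this fiber and all its images, which are dense.

{\bf Step 2: Limit functions.} By density we may assume that $\|\varphi\|_3<\infty$. By Proposition~\ref{p:LY} the functions $P^t\varphi$ are bounded in the norm $\|\cdot\|_2$, so they are equicontinuous. Choose $t_i\to\infty$ such that $P^{t_i+j}\varphi$ converges uniformly to a function $\varphi_j$, for every $j\in\Z$. Then $P\varphi_j=\varphi_{j+1}$ and $\sup_j\|\varphi_j\|_2<\infty$.

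The sequence $\nu((P^t\varphi)^2)$ is non-increasing, so $\nu(\varphi_j^2)$ does not depend on $j$. Hence equality holds almost everywhere in $(P\varphi_j)^2\leq P(\varphi_j^2)$. By Step 1 it holds everywhere. This means that
\begin{equation}\label{eq:determ}
\varphi_j=\varphi_{j-t}\circ F_w\quad\text{for every word $w$ of length $t$, wherever $F_w$ is defined.}
\end{equation}

{\bf Step 3: The limit functions are constant.} Let $R>0$. By \eqref{eq:determ}, $\sin(R\varphi_j)=P^t(\sin(R\varphi_{j-t}))$. The norms $\|\sin(R\varphi_{j-t})\|_2$ are bounded independently of $t$. We apply Proposition~\ref{p:LY} with $s=1$ and we let $t\to\infty$. This gives $|\sin(R\varphi_j)|_1\leq C$, with $C$ independent of $R$. The same holds for the cosine. Therefore $R|\partial_\theta\varphi_j|_0\leq C$ for all $R$, and $\varphi_j$ does not depend on $\theta$.

Now \eqref{eq:determ} reads $\varphi_0(\xi)=\varphi_{-t}(w\xi)$. Given $\xi$ and $\eta$, mixing provides words $w,w'$ of length $t$ with $d(w\xi,w'\eta)\leq C\lambda^{-t/4}$. The functions $\varphi_{-t}$ are uniformly Lipschitz, so $\varphi_0(\xi)=\varphi_0(\eta)$. Thus $\varphi_0$ is constant. Since $\osc(P^t\varphi)$ is non-increasing, it tends to zero.
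\end{proof}

Irrationality is not an open condition, but the following consequence of it is.

\begin{prop}\label{p:exp}
Let $f_0\in\cT_m$ be irrational. There are a neighborhood $\cV\subset\cT_m$ of $f_0$ and constants $C,\sigma_1>0$ such that every $f\in\cV$ has a unique stationary measure $\nu_f$, and
$$
\|P_f^t\varphi-\nu_f(\varphi)\|_\infty\leq C\lambda^{-\sigma_1t}\|\varphi\|_3.
$$
\end{prop}

\begin{proof}
Let $C_0$ be the constant in \eqref{eq:LY} for $s=2$, and let $\delta=1/(4C_0)$. The unit ball of $\|\cdot\|_2$ is relatively compact in the uniform norm. By Lemma~\ref{le:mix} there is $t_1$ such that $\osc(P_{f_0}^{t_1}\varphi)\leq\delta/2$ on this ball. The functions in the ball are uniformly Lipschitz in $\theta$. So by \eqref{eq:smoothdata} there is a neighborhood $\cV$ in which
$$
\osc(P_f^{t_1}\varphi)\leq\delta\|\varphi\|_2\quad\text{for all }\varphi.
$$

Let $f\in\cV$ and let $\nu_f$ be a stationary measure. Subtracting a constant we may assume that $\nu_f(\varphi)=0$. Then $u_t:=\|P_f^t\varphi\|_\infty\leq\osc(P_f^t\varphi)$, and \eqref{eq:LY} gives
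$$
u_{t+t_1}\leq\delta\|P_f^t\varphi\|_2\leq\frac14\Big(\lambda^{-\sigma t}\|\varphi\|_3+\max_{j\leq t}\lambda^{-\sigma(t-j)}u_j\Big).
$$
Choose $0<\sigma_1\leq\sigma$ with $\lambda^{\sigma_1t_1}\leq2$. Then
$$
\lambda^{\sigma_1(t+t_1)}u_{t+t_1}\leq\frac12\Big(\|\varphi\|_3+\max_{j\leq t}\lambda^{\sigma_1j}u_j\Big),
$$
and by induction $\lambda^{\sigma_1t}u_t\leq C\|\varphi\|_3$. The convergence implies the uniqueness of $\nu_f$.
\end{proof}

\section{Regularity of the exponents (Proof of Theorem~\ref{teo:main})}\label{sec:proof}

\subsection{Smoothness}

Define
$$
\varphi_f(\xi,\theta)=\sum_ap_a(\xi)\log|M_a(\xi)v_\theta|.
$$
By \eqref{eq:smoothdata} this is a $C^{k+1}$ function of $f$ in each of the norms $\|\cdot\|_s$.

\begin{prop}\label{p:smooth}
Let $\cV$ be as in Proposition~\ref{p:exp}. For $f\in\cV$ we have $\chi_2(f)=-\nu_f(\varphi_f)$. The three exponents are continuous on $\cV$, and of class $C^k$ along every smooth family in $\cV$.
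\end{prop}

\begin{proof}
{\bf Step 1: The formula for $\chi_2$.} By the cocycle relation,
$$
\sum_{j<t}P^j\varphi_f(\xi,\theta)=\sum_{|w|=t}p_w(\xi)\log|M_w(\xi)v_\theta|.
$$
The mean of $\log|Mv_\theta|$ over $\theta$ is $\log\|M\|+O(1)$. By \eqref{eq:M} and the boundedness of the holonomies, $\log\|M_w(\xi)\|=\log\|A^t(x)^{-1}\|+O(1)$ for any point $x$ whose future itinerary is $w\xi$. Averaging over $\theta$, and over $\xi$ with respect to $\mu^+$, the right hand side becomes
$$
\int\log\|A^t(x)^{-1}\|\,d\hat\mu_f+O(1).
$$
Dividing by $t$ and passing to the limit we get $\nu_f(\varphi_f)=-\chi_2(f)$.

Fix a point $(\xi,\theta)$ and let $c_t(f)=P_f^t\varphi_f(\xi,\theta)$. By Proposition~\ref{p:exp},
\begin{equation}\label{eq:ct}
|c_t(f)+\chi_2(f)|\leq C\lambda^{-\sigma_1t}\quad\text{on }\cV.
\end{equation}
In particular $\chi_2$ is continuous.

{\bf Step 2: The derivatives of $c_t$ grow at most polynomially.} Let $f_\tau$ be a smooth family in $\cV$, with $\tau$ in a closed ball. For a multi-index $\beta$ with $|\beta|\leq k+1$, let $P^{(\beta)}$ be the operator obtained by differentiating the formula for $P_{f_\tau}$ with respect to $\tau$. It has the form
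$$
P^{(\beta)}\varphi(\xi,\theta)=\sum_a\sum_{j\leq|\beta|}c_{a,j}(\xi,\theta)\,(\partial_\theta^j\varphi)(a\xi,g_a(\xi)\theta).
$$
By \eqref{eq:smoothdata} the coefficients and all their derivatives in $\theta$ are uniformly Lipschitz in $\xi$. As in Lemma~\ref{le:crude} we get $\|P^{(\beta)}\varphi\|_s\leq C\|\varphi\|_{s+|\beta|}$.

The function $c_t(f_\tau)$ is a finite sum of compositions of $C^{k+1}$ functions. By the chain rule, any of its derivatives of order at most $k+1$ is a sum of at most $C(t+1)^{k+1}$ terms
$$
P^{t_0}P^{(\beta_1)}P^{t_1}\cdots P^{(\beta_i)}P^{t_i}\,\partial_\tau^{\beta'}\varphi_{f_\tau}(\xi,\theta),
$$
where $i\leq k+1$ and $|\beta_1|+\dots+|\beta_i|+|\beta'|\leq k+1$. By Proposition~\ref{p:LY}, each power of $P$ is bounded uniformly in its exponent, with the loss of one derivative. The total loss is at most $(k+2)+(k+1)=s_0$. So each term is bounded by $C\|\partial_\tau^{\beta'}\varphi_{f_\tau}\|_{s_0+1}\leq C$.

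{\bf Step 3: Interpolation.} Let $d_t(\tau)=c_{t+1}(f_\tau)-c_t(f_\tau)$. By \eqref{eq:ct} and Step 2,
$$
\|d_t\|_{C^k}\leq C\|d_t\|_{C^0}^{\frac1{k+1}}\|d_t\|_{C^{k+1}}^{\frac k{k+1}}\leq C(t+1)^k\lambda^{-\frac{\sigma_1t}{k+1}}.
$$
So $c_t(f_\tau)$ converges in $C^k$, and $\tau\mapsto\chi_2(f_\tau)$ is $C^k$. Finally,
$$
\chi_1+\chi_2=\int\log|\det A|\,d\hat\mu_f,\qquad\chi_1+\chi_2+\chi_3=\int\log|\det Df|\circ h_f\,d\hat\mu_f.
$$
Both are $C^{k+1}$ functions of $f$, by Lemma~\ref{le:jets} and the analyticity of equilibrium states.
\end{proof}

\subsection{Density and simplicity}

We will use the invariance principle in the following form (\cite[Theorem D]{AV}, see also \cite{BGV}). Suppose that a H\"older $GL_2(\R)$ cocycle over $L$ is fiber bunched, and that its two exponents coincide for the equilibrium state of a H\"older potential. Then there is a continuous family of probabilities on $\PP$, indexed by $\T^3$, which is invariant under the cocycle and under its stable and unstable holonomies. This applies to $A$, which is fiber bunched since $\|A\|\|A^{-1}\|\leq\lambda^\eps<\lambda^\alpha$.

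We also use a standard local perturbation. Given a ball around a point $p$ and a matrix $G\in SL_3(\R)$ close to the identity, there is a volume preserving diffeomorphism supported in the ball which fixes $p$ and has derivative $G$ there. It tends to the identity in the $C^\infty$ topology as $G$ does.

\begin{proof}[Proof of Theorem~\ref{teo:main}]
Call $f\in\cU$ \emph{good} if it is transversal and irrational, and $\chi_1(f)>\chi_2(f)$. Each good map has a neighborhood $\cV$ as in Proposition~\ref{p:exp}. By the continuity in Proposition~\ref{p:smooth} we can shrink it so that $\chi_1>\chi_2$ on $\cV$. Let $\cO$ be the set of $C^\infty$ maps in the union of these neighborhoods. Part (3) follows from Proposition~\ref{p:smooth}.

{\bf Part (2).} On $\cO$ we have $\chi_1>\chi_2>0>\chi_3$. A dominated splitting extends continuously to the support of the measure, which is $\T^3$. So domination would give an invariant line in the unstable plane at the fixed point $h_f(0)$. This is impossible because the eigenvalues there are not real.

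{\bf Part (1).} We make $f$ good in three steps. Each step composes $f$ with a volume preserving diffeomorphism arbitrarily $C^\infty$ close to the identity.

First we make $f$ transversal, by Proposition~\ref{p:dense}. By Lemma~\ref{le:open} this property survives the next two steps.

Next we perturb near the fixed point. We take $G$ equal to the identity on the stable line, and to a small rotation on the unstable plane, for the conformal structure preserved there by $Df$. This shifts the argument of the eigenvalues by the angle of the rotation, so we can make $f$ irrational.

Finally suppose that $\chi_1(f)=\chi_2(f)$. We use the homoclinic loop argument of \cite{BGV}. Let $y\neq0$ be a point homoclinic to $0$ for $L$, and put
$$
H^u=\lim_{n\to\infty}A^n(L^{-n}y)A(0)^{-n},\qquad H^s=\lim_{n\to\infty}A(0)^{-n}A^n(y).
$$
By the invariance principle some probability on $\PP$ is invariant under both $A(0)$ and $H^sH^u$. As $f$ is irrational, this probability is the angular measure of the conformal structure preserved by $A(0)$. So $H^sH^u$ preserves that structure.

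We perturb in a ball around $p=h_f(y)$ which contains no other point of the closure of its orbit. We take $G$ equal to the identity on $E^s(p)$ and preserving $E^u(p)$, on which it acts by a matrix $G_0\in SL_2(\R)$ in the chart. The orbit of $p$, the unstable planes along it, and $A(0)$ do not change. By uniqueness of shadowing this orbit still corresponds to the orbit of $y$. The loop matrix becomes $H^sG_0H^u$. For a suitable $G_0$ arbitrarily close to the identity, it does not preserve the conformal structure. The new map is still irrational, so the argument above shows that its two unstable exponents are distinct. Hence it is good.
\end{proof}

\subsection{A formula for the derivative}

We finish with the series announced in the introduction. The derivative of $\chi_1$ follows from it and from the classical formula for the derivative of $\chi_1+\chi_2$.

\begin{prop}\label{p:formula}
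Let $f_\tau$ be a smooth curve in $\cO$. Let $P'$ and $\varphi'$ be the derivatives of $P_{f_\tau}$ and $\varphi_{f_\tau}$ at $\tau=0$, and let $f=f_0$. Then
$$
\left.\frac{d}{d\tau}\chi_2(f_\tau)\right|_{\tau=0}=-\nu_f(\varphi')-\sum_{j\geq0}\nu_f\big(P'P_f^j\varphi_f\big),
$$
and the series converges exponentially fast.
\end{prop}

\begin{proof}
We know that $c_t(f_\tau)$ converges to $-\chi_2(f_\tau)$ in $C^1$. Its derivative at $\tau=0$ is the value at $(\xi,\theta)$ of
$$
P_f^t\varphi'+\sum_{j<t}P_f^{t-1-j}P'P_f^j\varphi_f.
$$
The operator $P'$ annihilates the constants, because $P_{f_\tau}1=1$. Hence
$$
\|P'P_f^j\varphi_f\|_\infty\leq C\|P_f^j\varphi_f-\nu_f(\varphi_f)\|_2\leq C\lambda^{-\sigma_1j},
$$
by Propositions~\ref{p:LY} and~\ref{p:exp}. For fixed $j$ the corresponding term converges to $\nu_f(P'P_f^j\varphi_f)$ as $t\to\infty$. The formula follows by dominated convergence.
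\end{proof}

\end{document}
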